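\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\tp}{\tilde p}
\newcommand{\tq}{\tilde q}
\newcommand{\st}[2]{\medskip\noindent{\bf #1.} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{Primitive Yang-Baxter maps and Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.} An analogue of the Belavin-Drinfeld theorem is
proved for reversible quadrirational Yang-Baxter maps on algebraic
varieties of any dimension. A primitive map either is affine or acts
on an irreducible compact Hermitian symmetric space, such as a
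Grassmannian. The maps of the second kind are classified up to twist
in terms of classical $r$-matrices on rational and elliptic curves.
The elliptic case occurs for the Grassmannian $G(2,4)$ and for no
other space.}

\subsection*{Introduction.}

Drinfeld \cite{D} asked for a study of the set-theoretical solutions
of the quantum Yang-Baxter equation, now known as Yang-Baxter maps
\cite{V1}. For finite sets there is a structure theory \cite{ESS}, and
the primitive involutive solutions are known \cite{CJO}. The maps
arising in soliton theory are birational and depend on parameters.
For them the classification problem (see the review \cite{V2}) has
been studied mainly on the projective line, where Adler, Bobenko and
Suris \cite{ABS} and Papageorgiou, Suris, Tongas and Veselov
\cite{PSTV} found lists of normal forms.

In higher dimensions there are many constructions. Goncharenko and
Veselov \cite{GV} obtained maps on the Grassmannians from matrix KdV
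solitons. Other maps come from Poisson Lie groups \cite{WX,RV},
geometric crystals \cite{E,F} and matrix theta functions \cite{Od}.
All these constructions start with a group or a Lax matrix. Suris and
Veselov \cite{SV} recover the Lax matrix from the map, but they too
assume that a group action is given.

In this paper we start with an arbitrary variety and a Yang-Baxter map
on it. Besides reversibility and non-degeneracy we assume only
primitivity, which plays the role of the simplicity of the Lie algebra
in the theorem of Belavin and Drinfeld \cite{BD}. We show that, unless
the map is affine, the main features of the examples of \cite{GV} are
forced. The variety is a Hermitian symmetric space, the Lax matrix has
a pole of Zakharov-Shabat type, and its dependence on the spectral
parameter is rational or elliptic. We then describe all such maps by
linear data and determine when the elliptic case occurs.

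We do not classify the affine maps further. Nor do we list the linear
data on rational curves explicitly; the rational $r$-matrices are not
listed in \cite{BD} either.

\subsection*{Primitive Yang-Baxter maps and main results.}

Let $X$ be a smooth irreducible complex projective variety and
$\Delta\subset{\bf C}$ a disc. Let
$R(\lambda,\mu)(x,y)=(\tilde x,\tilde y)$ be a meromorphic map from
$X^2\times\Delta^2$ to $X^2$. It is rational in $x,y$, while its
dependence on $\lambda,\mu$ may be transcendental or absent. The word
{\it generic} means outside a countable union of proper analytic
subsets. We always assume the Yang-Baxter relation and reversibility,
$$R_{12}(\lambda,\mu)R_{13}(\lambda,\nu)R_{23}(\mu,\nu)=
R_{23}(\mu,\nu)R_{13}(\lambda,\nu)R_{12}(\lambda,\mu),$$
$$PR(\mu,\lambda)P\,R(\lambda,\mu)=Id,\qquad P(x,y)=(y,x).$$
We also assume that $R$ is {\it quadrirational}: the maps
$y\mapsto\tilde y$ and $x\mapsto\tilde x$ are birational for generic
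values of the other arguments. Maps are {\it equivalent} if they differ
by shrinking $\Delta$ and by a birational change of the variable $x$
depending meromorphically on its parameter.

Write $p=(x,\lambda)$, $q=(y,\mu)$, $\tp=(\tilde x,\lambda)$,
$\tq=(\tilde y,\mu)$. Define birational maps $a_p(\zeta)$ of $X$ by
$\tilde y=a_p(\mu)y$, and let $a_p$ act on $X\times\Delta$ fibrewise.
Reversibility and the third component of the Yang-Baxter relation give
\begin{equation}\label{map}
\tq=a_p\,q,\qquad \tp=a_{\tq}^{-1}p,
\end{equation}
\begin{equation}\label{ref}
a_pa_q=a_{\tq}a_{\tp}.
\end{equation}
Each of the pairs $(p,q)$, $(p,\tq)$, $(\tp,q)$, $(\tp,\tq)$ can be taken
as independent variables. Conversely, (\ref{map}) and (\ref{ref}) imply
the Yang-Baxter relation and reversibility. Indeed, as in \cite{ESS},
in the variables $p_1,\ a_{p_1}p_2,\ a_{p_1}a_{p_2}p_3$ the map $PR$
applied to adjacent factors becomes a transposition.

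We call $R$ {\it primitive} if for generic $\zeta$ the generic maps
$a_p(\zeta)a_{p'}(\zeta)^{-1}$ are non-trivial and have no common
invariant fibration $X\dashrightarrow Y$ with $0<\dim Y<\dim X$. On a
curve this only says that $a_p$ depends on $p$. We call $R$ {\it affine}
if $X$ can be identified birationally with a commutative algebraic
group, possibly depending on $\zeta$, so that each $a_p(\zeta)$ is a
group automorphism followed by a translation.

Recall the {\it irreducible compact Hermitian symmetric spaces}. Let
$\g=\g_{-1}\oplus\g_0\oplus\g_1$ be a simple Lie algebra graded by the
eigenvalues of an element $h\ne0$. Then $X$ is the variety of
subalgebras conjugate to $\g_{-1}\oplus\g_0$. These varieties are the
Grassmannians $G(k,n)$, the quadrics of dimension at least 3, the
Lagrangian Grassmannians, the spinor varieties and two exceptional
spaces of dimensions 16 and 27.

For $x\in X$ let $\pp_x$ be the corresponding subalgebra, $\n_x$ its
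nilradical and $h_x$ a grading element for it. We use the following
classical facts: $\Aut X\subset\Aut\g$, the holomorphic vector fields
on $X$ form $\g$, and the Killing form identifies $\n_x$ with $T^*_xX$.
As $t\to0$ the automorphism $t^{h_x}$ moves a generic point of $X$ to
$x$. The value of a vector field $\xi$ at $x$ is denoted by
$\xi\cdot x$.

\st{Theorem 1}{A primitive Yang-Baxter map either is affine or is
equivalent to a map with the following properties.

{\rm (i)} $X$ is an irreducible compact Hermitian symmetric space,
$R(\lambda,\lambda)=P$, and $a_p(\zeta)$ is a matrix
$A(p;\zeta)\in\Aut X$. For generic $p$ it has the form
\begin{equation}\label{pole}
A(p;\zeta)=(\zeta-\lambda)^{h_x}B(p;\zeta),
\end{equation}
with $B$ holomorphic and invertible at $\zeta=\lambda$.

{\rm (ii)} There is a function
$r(\zeta,\lambda)=\frac{Id}{\zeta-\lambda}+r_0(\lambda)+O(\zeta-\lambda)$
with values in $\End\g$ which satisfies the generalized classical
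Yang-Baxter equation
\begin{equation}\label{cybe}
[r(\zeta,\lambda)\alpha,\,r(\zeta,\mu)\beta]=
r(\zeta,\lambda)[\alpha,\,r(\lambda,\mu)\beta]+
r(\zeta,\mu)[r(\mu,\lambda)\alpha,\,\beta]
\end{equation}
and is such that for generic $p$ and all $u\in T_xX$
\begin{equation}\label{sys}
\partial_uA\,A^{-1}=r(\zeta,\lambda)\alpha .
\end{equation}
Here $\alpha$ is the unique element of $\n_x$ with
$(r_0(\lambda)\alpha)\cdot x=u$.

{\rm (iii)} The disc $\Delta$ embeds in a projective curve $C$ of
geometric genus $0$ or $1$ so that, in a suitable basis of $\g$
depending on $\zeta$, the entries of $A(p;\zeta)$ are rational functions
of $\zeta\in C$.}

In particular, primitive maps without parameters are affine, and a
surface with a primitive non-affine map is birational to ${\bf CP}^2$,
on which the maps $a_p$ are projective.

To state the converse, let $C$ be an integral projective curve and
$\cA$ a coherent sheaf of Lie algebras on it with
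$H^0(\cA)=H^1(\cA)=0$. Suppose that over a disc $\Delta$ in the smooth
part of $C$ it is identified with the trivial bundle with fibre $\g$.
Its $r$-matrix is defined by saying that $r(\cdot,\lambda)\alpha$ is the
section of $\cA(\lambda)$ with residue $\alpha$. For $p=(x,\lambda)$ let
$\cA^p$ be the modification of $\cA$ in which the completed stalk
$\g[[t]]$, $t=\zeta-\lambda$, is replaced by the lattice
$$L_x=t^{h_x}\g[[t]]=t^{-1}\n_x+\pp_x+t\,\g[[t]].$$
A meromorphic function $A(p;\zeta)\in\Aut X$ will be called a
{\it horizontal family} if for generic $p$ it extends to an isomorphism
$\cA\to\cA^p$, and its derivatives $\partial A\,A^{-1}$ in $x$ and
$\lambda$ are sections of $\cA(\lambda)$.

Suppose that $c_\nu(\zeta)\in\Aut X$ is a holomorphic family of
commuting functions of $\zeta$ with $c_\nu A(p)c_\nu^{-1}=A(c_\nu p)$. If
$A(p)$ satisfies (\ref{map}), (\ref{ref}), then so does $A(p)c_\lambda$.
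We call this operation a {\it twist} (cf. \cite{Re}).

\st{Theorem 2}{Every horizontal family defines by {\rm (\ref{map})} a
primitive Yang-Baxter map. Every primitive non-affine Yang-Baxter map
is equivalent to a twist of such a map. A horizontal family is
determined by $\cA$ and by its value at one generic point.}

\st{Theorem 3}{Every irreducible compact Hermitian symmetric space
carries a map as in Theorem 1 with rational $C$. The curve $C$ can be
elliptic only for $X=G(2,4)$, and for this space every elliptic curve
occurs.}

\subsection*{The group of a Yang-Baxter map.}

For a tangent vector $u$ to $X\times\Delta$ at $p$ put
$\rho_p(u)=\partial_ua_p\,a_p^{-1}$. This is a rational vector field
$\rho_p(u;\zeta)$ on $X$ depending on $\zeta$. Differentiating
(\ref{ref}) in $p$ with $q$ fixed we get
\begin{equation}\label{rho}
\rho_p(u)=\rho_{\tq}(v)+a_{\tq}\,\rho_{\tp}(\tilde u),\qquad
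v=\rho_p(u;\mu)\cdot\tilde y .
\end{equation}
Here $\tilde u=\partial_u\tp$. The map $u\mapsto\tilde u$ is bijective by
quadrirationality.

\st{Lemma 1}{For a primitive map the products of the transformations
$a_pa_{p'}^{-1}$ have bounded degree.}

\pf In a meromorphic family of birational maps the degree is maximal
for generic members. So we may fix a generic $\zeta$ and consider only
generic products.

Suppose first that some polar divisors of $\rho_p$ move with $p$. Let
$S$ be the Zariski closure, in the Chow variety of $X$, of the set of
these moving prime divisors. For generic $(p,\tq)$ they are neither
poles of $\rho_{\tq}$ nor exceptional for $a_{\tq}^{\pm1}$. By
(\ref{rho}) the map $a_{\tq}$ therefore sends the moving poles of
$\rho_{\tp}$ to those of $\rho_p$. So generic maps $a_q$ act birationally
on $S$, and they preserve the non-constant rational map
$$\pi:\ z\mapsto\{D\in S:\ z\in D\}$$
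from $X$ to the Chow variety of $S$. By primitivity $\pi$ is generically
finite.

Pass to a smooth model of $X$ on which $\pi$ is a morphism. There the
generic member of each component of $S$ misses any given point. Let $H$
be the sum of generic members of all the components. It is nef. It is
also big, since a generic point is isolated in the intersection of the
members passing through it. A generic member does not contain the image
of an exceptional divisor of a given birational map, so its pull-back
is its strict transform. Thus all our products preserve the numerical
class of $H$. A multiple of $H$ exceeds an ample class, so their degrees
are bounded.

Suppose now that no pole moves. Then the fields $\rho_p(u)$ span a
finite-dimensional space $E$. By (\ref{rho}) it is invariant under
generic $a_q$. Differentiating in $q$ we see that it is a Lie algebra.
For $p$ close to $p'$ the map $a_pa_{p'}^{-1}$ lies in the corresponding
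local Lie group. The products of $\dim E$ such maps fill a neighbourhood
$U$ of the identity, so the degree is bounded on $U$. A product of any
number of factors $a_{p_i}a_{p_i'}^{-1}$ lies in $U$ when each $p_i$ is
close enough to $p_i'$. This open set of parameters contains generic
ones, so the same bound holds for all products. \epf

Let $\cM$ be the field of meromorphic functions of $\zeta\in\Delta$ and
$\overline\cM$ its algebraic closure. The generic maps $a_pa_{p'}^{-1}$
generate a group $\Gamma$ of birational transformations of $X$ over
$\cM$. Weil's regularization theorem says that a group of bounded degree
is contained in an algebraic group acting faithfully and regularly on a
birational model (\cite{W}; see \cite[Theorem 2.5]{C} and \cite{Y}). Let
$G$ be the Zariski closure of $\Gamma$ in such a group over
$\overline\cM$.

Finitely many elements of $\overline\cM$ are meromorphic on a smaller
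disc, and we shall shrink $\Delta$ without comment. An element of $G$ is
determined by its values at a suitable finite set of points. Hence
$a_pa_{p'}^{-1}\in G$ is meromorphic in $p,p',\zeta$. It follows that $G$
is connected and does not change when $\Delta$ shrinks. Density is a
countable set of rank conditions, so $\Gamma$ remains dense after
specialization at a generic $\zeta$.

If (\ref{ref}) is written for $(p,q)$ and $(p',q)$, it gives
$$a_{\tq}\,(a_{\tp}a_{\tp'}^{-1})\,a_{\tq}^{-1}=
(a_pa_{p'}^{-1})(a_{\tq'}a_{\tq}^{-1}).$$
So the maps $a_p$ normalize $G$. By primitivity and Rosenlicht's theorem
$G$ has an open orbit. We replace $X$ by this orbit, which may depend on
$\zeta$. The maps $a_p$ are its automorphisms.

Suppose that $G$ has a non-trivial connected commutative characteristic
subgroup. Its orbits form an invariant fibration, so it acts
transitively, and hence simply transitively. The maps $a_p$ normalize
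it, so $R$ is affine. Otherwise $G$ has finite centre, so it is linear,
and its radical is trivial.

{\it From now on $G$ is semisimple.} We may then take it independent of
$\zeta$. Let $A(p;\zeta)\in\Aut\g$ be the action of $a_p(\zeta)$ on its
Lie algebra. This matrix is meromorphic and satisfies (\ref{ref}), as in
\cite{SV}. Since $G\to\Aut\g$ is finite and $a_p\in Ga_{p_0}$ for a fixed
$p_0$, the automorphism $a_p(\zeta)$ of $X$ is holomorphic wherever
$A(p;\zeta)$ is. We denote both by $A$. The fields
$\rho_p(u)=\partial_uA\,A^{-1}$ lie in $\g\otimes\cM$. Unless stated
otherwise, $u$ will now be tangent to $X$.

\st{Lemma 2}{{\rm (a)} For generic $\zeta$ the elements
$\partial_uA\,A^{-1}$ span $\g$, and so do the elements
$A^{-1}\partial_uA$.

{\rm (b)} Let $V$ be $TX$ or $T^*X$. Suppose that the maps
$\theta_p:T_xX\to V_x$ are meromorphic in $p$, generically invertible,
and satisfy
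\begin{equation}\label{theta}
\theta_p(u)=A(\tq;\lambda)\,\theta_{\tp}(\tilde u).
\end{equation}
Put $T_\lambda(\alpha)=\rho_p(\theta_p^{-1}\alpha)$. Then for generic
$\lambda$ this function of $\alpha\in V$ has no poles, and its values
span a finite-dimensional space $E_\lambda\subset\g\otimes\cM$.}

\pf (a) By (\ref{rho}) the first span is invariant under generic
$A(q;\zeta)$. So it is an ideal, and it equals the second span. On the
quotient of $\g$ by this ideal the matrices $A(p)$ do not depend on $x$,
so they commute by (\ref{ref}). Since $G$ is semisimple, the quotient is
zero.

(b) Rename $\tq$ as $q$ in (\ref{rho}). We obtain
\begin{equation}\label{T}
T_\lambda(g\alpha)=A(q)\,T_\lambda(\alpha)+
\rho_q\bigl(T_\lambda(g\alpha;\mu)\cdot y\bigr),\qquad g=A(q;\lambda).
\end{equation}
Let $Z\subset X$ be a prime polar divisor of $T_\lambda(\,\cdot\,;\zeta)$
for a generic $\zeta$. By (\ref{T}), $gZ$ is a polar divisor of
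$T_\lambda(\,\cdot\,;\zeta)$ or of $T_\lambda(\,\cdot\,;\mu)$, so it does
not move with $y$. Hence the fields $g^{-1}\partial_yg$ are tangent to
$Z$ for all generic $q$. They span $\g$ by (a), which contradicts
transitivity.

On a compactification of $X$ the poles of $T_\lambda(\,\cdot\,;\zeta)$
thus lie on the boundary, and their orders are bounded independently of
$\zeta$. So $T_\lambda(\alpha;\zeta)$ is a finite sum of products
$f_i(\alpha)\xi_i(\zeta)$. \epf

\subsection*{The pole of the Lax matrix.}

\st{Lemma 3}{The matrix $A(p;\zeta)$ has a pole at $\zeta=\lambda$.}

\pf Suppose it does not. We shall construct a left-symmetric product on
a semisimple Lie algebra, which is impossible \cite{H}. The construction
is an infinitesimal version of the bijective cocycle of \cite{ESS}.

Put $\delta(p)=A(p;\lambda)^{-1}x$. From (\ref{map}) and (\ref{ref}) we
have
$$\delta(\tp)=A(q;\lambda)^{-1}\delta(p).$$
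The closure of the image of $x\mapsto\delta(p)$ is therefore
$G$-invariant, so this map is dominant. The maps
$\theta_p(u)=A(p;\lambda)\partial_u\delta$ satisfy (\ref{theta}), and
Lemma 2 applies with $V=TX$.

Let $M=A(p)A(q)=A(\tq)A(\tp)$, with $\lambda$ and $\mu$ fixed. Take
$w_1=\delta(\tp)$ and $w_2=\delta(q)$ as local coordinates. If only $w_1$
varies, then $q$ is fixed and
$$\dot MM^{-1}=\rho_p(\dot x)=T_\lambda(M(\lambda)\dot w_1).$$
By reversibility, if only $w_2$ varies, then
$\dot MM^{-1}=T_\mu(M(\mu)\dot w_2)$. Define
$$\xi\circ T_\mu(\beta)=
\frac{d}{ds}\,T_\mu\bigl(e^{s\xi(\mu)}\beta\bigr)\Big|_{s=0}.$$
The compatibility condition of the two equations for $M$ is
\begin{equation}\label{ls}
[\xi,\eta]=\xi\circ\eta-\eta\circ\xi,\qquad
\xi=T_\lambda(\alpha),\quad\eta=T_\mu(\beta).
\end{equation}
Since there is no pole on the diagonal, this holds by continuity for
$\lambda=\mu$ as well.

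By Lemma 2(a) we can choose generic $\lambda_1,\dots,\lambda_N$ so that
the values of $\e=E_{\lambda_1}+\dots+E_{\lambda_N}$ at a generic $\zeta$
fill $\g$. Composition with the maps $T_{\lambda_j}$ realizes $\e^*$ as a
space of 1-forms on the disjoint union of $N$ copies of $X$. By
(\ref{T}), every linear relation between elements
$T_{\lambda_j}(A(q;\lambda_j)\alpha)$ implies the same relation between
the elements $T_{\lambda_j}(\alpha)$. So $\e^*$ is invariant under the
map acting as $A(q;\lambda_j)$ on the $j$-th copy. This holds for generic
$q$, and by continuity for $\mu=\lambda_i$ and generic $y$.
Differentiating in $y$, we see that for $\xi\in\e$ the operation
$\xi\circ$ is a well-defined linear operator on $\e$.

By (\ref{ls}), $\e$ is a Lie algebra. The map $\xi\mapsto\xi\circ$ is a
representation, being given by Lie derivatives. The radical of $\e$
vanishes at generic $\zeta$, so $\e$ is semisimple. Equation (\ref{ls})
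says that the identity map of $\e$ is a 1-cocycle. By Whitehead's lemma
there is $\varepsilon\in\e$ with $\xi=\xi\circ\varepsilon$ for all $\xi$.
Then $\varepsilon\circ\xi=\xi+[\varepsilon,\xi]$, so the operator
$\varepsilon\circ$ has trace $\dim\e\neq0$. But a semisimple algebra acts
by traceless operators. \epf

\st{Lemma 4}{The group $G$ is simple, $X$ is a compact Hermitian
symmetric space with Lie algebra of vector fields $\g$, and $A$ has the
form {\rm (\ref{pole})}.}

\pf Consider the lattice $L(q)=A(q;\mu+t)\,\g[[t]]$. By the Cartan
decomposition it lies in the $G({\bf C}[[t]])$-orbit $O_h$ of
$t^h\g[[t]]$, for a dominant coweight $h$. This coweight is the same for
all generic $q$, and $h\ne0$ by Lemma 3. Let $\g=\bigoplus\g_j$ be the
grading by $h$, and $Q$ the parabolic subgroup with Lie algebra
$\g_{\le0}$. The stabilizer of $t^h\g[[t]]$ has Lie algebra
\begin{equation}\label{stab}
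\bigoplus_j\,t^{\max(j,0)}\g_j[[t]],
\end{equation}
and evaluation at $t=0$ gives an equivariant projection $O_h\to G/Q$.

Relation (\ref{ref}) near $\zeta=\mu$ gives
$L(\tq)=A(p;\mu+t)L(q)$. Thus $y\mapsto L(q)$ is a rational map
$X\dashrightarrow O_h$ over $\cM$, equivariant for $\Gamma$ acting on
$O_h$ through Taylor series. Its composition with the projection to
$G/Q$ is $G$-equivariant. By primitivity this composition is finite, and
since $Q$ is connected it is an isomorphism. So $X=G/Q$ and $Q$ is
maximal. The action is faithful, so $G$ is simple with trivial centre.

We claim that the 1-jets $(b,\,b'b^{-1})$ of the elements
$b(\zeta)\in\Gamma$ are Zariski dense in $G\ltimes\g$ over
$\overline\cM$ (the argument is that of Cassidy's theorem \cite{Cas}).
Their closure projects onto $G$ and meets $\g$ in an ideal. If this ideal
is zero, then $b'b^{-1}$ is the value at $b$ of a regular cocycle of $G$.
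Such a cocycle is a coboundary, so $b'=\Theta b-b\Theta$ for a fixed
$\Theta\in\g\otimes\overline\cM$. Solutions of this linear equation have
poles only where $\Theta$ does. But $b=A(p)A(p')^{-1}$ has a pole at the
arbitrary point $\lambda$. This proves the claim.

Let $J$ be the Zariski closure of the jets of $\Gamma$ of an order high
enough to act on $O_h$. The map $X\dashrightarrow O_h$ is
$J$-equivariant, so the $J$-orbit of $L(q)$ has dimension at most
$\dim X$. Since $J$ maps onto $G\ltimes\g$, formula (\ref{stab}) gives
\begin{equation}\label{dim}
\dim\g_{\ge1}+\dim\g_{\ge2}\le\dim X .
\end{equation}
But $\dim X=\dim\g_{\ge1}$, so $\g_{\ge2}=0$. Hence $X$ is Hermitian
symmetric and $L(q)=L_y$, which is (\ref{pole}). \epf

\subsection*{Classical $r$-matrix and spectral curve.}

Consider first any meromorphic $A(p;\zeta)\in\Aut X$ of the form
(\ref{pole}). Locally we can write $A=\gamma(x)\,t^hB$, where
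$t=\zeta-\lambda$, the element $h$ is fixed and $\gamma(x)\in G$. Then
\begin{equation}\label{loc}
\rho_p(u)=\partial_u\gamma\,\gamma^{-1}+
\gamma\,t^h(\partial_uB\,B^{-1}).
\end{equation}
The second term lies in $L_x$. So $\rho_p(u)$ has at most a simple pole
at $\lambda$, with a residue $\theta_p(u)\in\n_x$. Its constant term is a
vector field whose value at $x$ is $u$.

The lattice $A(p)^{-1}\g[[t]]$ determines the subalgebra
$x^*(p)=B(\lambda)^{-1}\g_{\ge0}$. This is a point of the opposite flag
variety, which has the same dimension as $X$. The conditions
$\theta_p(u)=0$ and $\partial_ux^*=0$ both say that
$\partial_uB\,B^{-1}\in\g_{\ge0}$ at $t=0$. Hence $\theta_p$ is
generically invertible if and only if $x\mapsto x^*(p)$ is dominant. If
(\ref{ref}) holds, then
\begin{equation}\label{star}
x^*(\tp)=A(q;\lambda)^{-1}x^*(p).
\end{equation}

\st{Lemma 5}{Let $A$ have the form {\rm (\ref{pole})}, and define
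$\tp,\tq$ by {\rm (\ref{map})}. Then
$$f=A(\tp)^{-1}A(\tq)^{-1}A(p)A(q)$$
is holomorphic at $\zeta=\lambda$ and $\zeta=\mu$. If $f$ does not depend
on $p,q$, then $f=1$ and $R(\lambda,\lambda)=P$. If in addition
$\theta_p$ is generically invertible, then $R$ is quadrirational and
primitive.}

\pf The products $A(p)A(q)$ and $A(\tq)A(\tp)$ both send the standard
lattice to $L_x$ at $\lambda$ and to $L_{\tilde y}$ at $\mu$. This gives
the first statement.

Let $f$ be independent of $p,q$. Fix generic $x,y,\lambda$ and let
$\mu\to\lambda$ through generic values. By (\ref{pole}) we have
$\tilde y\to x$. Therefore on a small circle around $\lambda$
$$A(\tp)=A(\tq)^{-1}A(p)A(q)f^{-1}\longrightarrow A(y,\lambda)f^{-1}.$$
Inside the circle $A(\tp)$ has only the simple pole at $\lambda$, so the
residues converge. Their images are $\n_{\tilde x}$ and $\n_y$, which
have equal dimensions. Hence $\tilde x\to y$, and then $f=1$.

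If $\theta_p$ is invertible, then $x^*$ is generically finite. Comparing
degrees in (\ref{star}), we see that $x\mapsto\tilde x$ is birational.
The spaces $\n_x$ span $\g$, so the fields $\rho_p(u;\zeta)$ span $\g$ for
generic $\zeta$. Since $\pp_x$ is a maximal subalgebra, $R$ is primitive.
\epf

We now return to the {\it proof of Theorem 1}. Part (i) follows from
Lemmas 4 and 5.

By (\ref{star}) the closure of the image of $x^*$ is $G$-invariant. So
$x^*$ is dominant and $\theta_p:T_xX\to\n_x=T_x^*X$ is invertible. The
residue of (\ref{rho}) at $\lambda$ is (\ref{theta}). By Lemma 2 the
components of $T_\lambda(\alpha;\zeta)$ are regular functions on $T^*X$
which are linear on the fibres. Such functions are holomorphic vector
fields on $X$, that is, elements of $\g$. Therefore
$$T_\lambda(\alpha;\zeta)=r(\zeta,\lambda)\alpha,\qquad\alpha\in\n_x,$$
with an operator $r(\zeta,\lambda)$ {\it independent of $x$}. It is
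meromorphic and has a simple pole on the diagonal with residue $Id$. We
may assume that it has no other poles in $\Delta^2$. Together with
(\ref{loc}) this gives (\ref{sys}).

Now $E_\lambda=r(\cdot,\lambda)\g$. By linearity (\ref{T}) extends to all
$\alpha\in\g$:
\begin{equation}\label{key}
A(q)\,r(\cdot,\lambda)\alpha=r(\cdot,\lambda)g\alpha-\rho_q(v),\qquad
v=(r(\mu,\lambda)g\alpha)\cdot y .
\end{equation}
Differentiating in $y$ along a vector $u$ we get
$$[\rho_q(u),\ r(\cdot,\lambda)g\alpha-\rho_q(v)]\in E_\lambda+E_\mu .$$
The bracket $[\rho_q(u),\rho_q(v)]$ lies in $E_\mu$ by the Maurer-Cartan
equation. Hence $[E_\lambda,E_\mu]\subset E_\lambda+E_\mu$. An element of
$E_\lambda+E_\mu$ is determined by its residues at $\lambda$ and $\mu$,
and computing them gives (\ref{cybe}). This proves (ii).

Place the origin at a generic point of $\Delta$. Let
$W\subset\g((\zeta))$ be spanned by the Taylor coefficients of the
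functions $r(\zeta,\lambda)\alpha$ at $\lambda=0$. By (\ref{cybe}) it is a
subalgebra, and it is complementary to $\g[[\zeta]]$. We use the
following theorem of Abedin \cite[Theorems A and D]{Ab}, which builds on
work of Cherednik, Ostapenko, and Burban and Galinat \cite{BG}.

\medskip\noindent{\it Let $\g$ be simple and $W\subset\g((\zeta))$ a
subalgebra complementary to $\g[[\zeta]]$. Put
$O=\{\phi\in{\bf C}((\zeta)):\phi W\subset W\}$. Then ${\rm Spec}\,O$ is
completed by one smooth point, with formal coordinate $\zeta$, to an
integral projective curve $C$ of geometric genus at most $1$. The
algebras $W$ and $\g[[\zeta]]$ define a coherent sheaf of Lie algebras
$\cA$ on $C$ with $H^0=H^1=0$. If the genus is $1$, then $C$ is smooth and
$W$ comes, up to a change of coordinate and gauge, from an elliptic
solution of the usual classical Yang-Baxter equation.}\medskip

Our series converge. So we may identify $\Delta$ with a disc in $C$ over
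which $\cA$ is the trivial bundle. The $r$-matrix of $\cA$ is $r$, because
the Taylor coefficients of both lie in $W$ and have the same polar parts.
Thus
$$E_{\lambda_1}+\dots+E_{\lambda_N}=H^0(\cA(\lambda_1+\dots+\lambda_N)).$$
For large $N$ these sections generate $\cA$ away from the points
$\lambda_j$, which can be moved. By (\ref{key}) we have
$A(q)E_\lambda\subset E_\lambda+E_\mu$. So $A(q)$ maps rational sections
of $\cA$ to rational sections, which proves (iii) and completes the proof
of Theorem 1.

We also see that $A(q)$ maps $\cA$ into itself away from $\mu$. By
(\ref{pole}) it gives an injection $\cA\to\cA^q$. The two sheaves have the
same Euler characteristic, so {\it $A(q)$ is an isomorphism
$\cA\to\cA^q$.}

\subsection*{From $r$-matrices back to Yang-Baxter maps.}

Let us prove Theorem 2. Let $A$ be a horizontal family. Put $M=A(p)A(q)$
and $M'=A(\tq)A(\tp)$, so that $f=M'^{-1}M$. Away from $\lambda$ and $\mu$
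the matrices $M$ and $M'$ are automorphisms of $\cA$, and their
logarithmic derivatives in $p,q$ are sections of $\cA$. Hence
$df\,f^{-1}$ is a section of $\cA$ there. By Lemma 5 it is regular at
$\lambda$ and $\mu$ too, so it vanishes.

If $\theta_p(u)=0$, then $\rho_p(u)\in H^0(\cA)=0$, and $u=0$ by
(\ref{loc}). Lemma 5 now shows that $A$ defines a primitive Yang-Baxter
map.

Next suppose only that $\cA^p\cong\cA$ for generic $p$. Then $\cA^p$ has
no cohomology, so
$$H^0(\cA(\lambda))\cong t^{-1}\g[[t]]/L_x .$$
Hence there is a unique 1-form $\rho^0$ on $X\times\Delta$, with values in
$H^0(\cA(\lambda))$, which is congruent modulo $L_x$ to
$d(\gamma t^h)(\gamma t^h)^{-1}$. Every horizontal family solves the
linear system
$$dA=\rho^0A .$$
This system depends only on $\cA$, which proves the last statement of the
theorem.

Finally, let $A$ come from a primitive non-affine map. It solves the
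system in the directions of $X$. Therefore
$$dA\,A^{-1}-\rho^0=(A\kappa)\,d\lambda,$$
where $\kappa(p;\zeta)\in\g$ is holomorphic at $\lambda$ and acts on $\cA$
as a derivation. The curvature of $\rho^0$ equals
$-A(d_x\kappa\wedge d\lambda)$, and it is a section of $\cA$ away from
$\lambda$. So $d_x\kappa$ takes values in $H^0(\cA)=0$, and $\kappa$ does
not depend on $x$. Solve $c_\lambda^{-1}\partial_\lambda c_\lambda=\kappa$,
$c_0=1$, in the algebraic group $\Aut\cA$. Then
$A_0(p)=A(p)c_\lambda^{-1}$ is a horizontal family.

The family $c_\nu A_0(c_\nu^{-1}p)$ is also horizontal. So it equals
$A_0(p)\hat c_\nu$, where $\hat c_\nu$ is independent of $p$ and
$\hat c_0=1$. Relation (\ref{ref}) for $A$ becomes
$$A_0(p)A_0(c_\lambda q)\,\hat c_\lambda c_\mu=
A_0(\tq)A_0(c_\mu\tp)\,\hat c_\mu c_\lambda .$$
The products of the matrices $A_0$ on the two sides are equal, by
(\ref{ref}) for $A_0$. Hence $\hat c_\lambda c_\mu=\hat c_\mu c_\lambda$.
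Taking $\mu=0$ gives $\hat c_\lambda=c_\lambda$, and then the $c_\lambda$
commute. So $A$ is a twist of $A_0$, and Theorem 2 is proved.

\subsection*{Rational and elliptic maps.}

We now prove Theorem 3. For the rational examples we use the dressing
factors of soliton theory \cite{ZSh,TU}. Let $\tau$ be a Chevalley
involution of $\g$ with $\tau h=-h$. For generic $x$ the subalgebras
$\pp_x$ and $\tau\pp_x$ are opposite. They determine a grading element
$h_x$ which is rational in $x$ and satisfies $\tau h_x=-h_x$. On a disc not
containing $0$ put
$$A(x,\lambda;\zeta)=
\Bigl(\frac{\zeta-\lambda}{\zeta+\lambda}\Bigr)^{h_x}.$$
Then $A(-\zeta)=\tau A(\zeta)\tau$. The function $f$ of Lemma 5 is thus
regular at $\pm\lambda$ and $\pm\mu$. It equals $1$ at infinity, so $f=1$.
Since $x^*=\tau\pp_x$ is dominant, Lemma 5 gives a primitive map. For
$X=G(k,n)$ and $\tau\xi=-\xi^T$ the matrix $A$ is the projective class of
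$$I+\frac{2\lambda}{\zeta-\lambda}\,\Pi,$$
where $\Pi$ is the orthogonal projector onto $x$. This is the
complexification of the Euclidean map of \cite{GV}.

Suppose that $C$ is elliptic. By \cite{BD} we have $\g=sl_n$, and
$\cA=\End_0V$ is the sheaf of traceless endomorphisms of a stable bundle
$V$ of rank $n$ and degree $d$ prime to $n$ (see \cite{BH}). Hence
$X=G(k,n)$. Let $V^p\subset V$ be the sheaf of sections whose value at
$\lambda$ lies in the $k$-plane $x$. Then $\cA^p=\End_0V^p$ and
$\deg V^p=d-n+k$.

An isomorphism $\cA\cong\cA^p$ comes from an isomorphism of $V^p$ with
$V\otimes\ell$ or with $V^*\otimes\ell$, where $\ell$ is a line bundle. The
first is impossible, since $n$ does not divide $k$. In the second case
$A$ is an outer automorphism of $sl_n$ preserving $X$, so $n=2k>2$. The
degrees give
$$2d+k\equiv0\pmod{2k}.$$
Thus $k$ divides $2d$. Since $d$ is prime to $k$, we get $k=2$.

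Conversely, let $V$ be a stable bundle of rank $4$ and degree $1$ on any
elliptic curve. We use Atiyah's classification \cite{At}. Every line
bundle $\ell$ of degree $0$ has a non-zero map to $V$, unique up to a
scalar, and this map vanishes nowhere. The images of the fibres
$\ell_\lambda$ sweep out a set of dimension at most one in
${\bf P}(V_\lambda)={\bf CP}^3$. A generic line $x\in G(2,4)$ misses it.

We claim that $V^p$ is then stable. It has degree $-1$. If it were not
stable, it would contain a semistable subbundle of rank at most $3$ and
non-negative degree. This degree would be $0$ by the stability of $V$. So
$V^p$ would contain a line bundle of degree $0$, contrary to the choice of
$x$.

A stable bundle of rank $4$ and degree $-1$ is determined by its
determinant. Hence $V^p\cong V^*\otimes\ell$ whenever
$\ell^4=(\det V)^2(-2\lambda)$. Choose such an $\ell$ holomorphically in
$\lambda\in\Delta$. The isomorphism is unique up to a scalar and is found
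from linear equations, so it is meromorphic in $p$. Composing with
$\xi\mapsto-\xi^T$ we get isomorphisms $A(p):\cA\to\cA^p$. Their values lie
in $\Aut G(2,4)=\Aut sl_4$. All fibres of $\cA$ are simple, so all its
derivations are inner and the family is horizontal. Theorem 2 gives the
required map, and Theorem 3 is proved.

\subsection*{Generalization: products of Hermitian symmetric spaces.}

The map of \cite{GV} on general projectors acts on
$G(k,n)\times G(n-k,n)$ through the group $PGL_n\times PGL_n$. It is not
primitive, but it satisfies $R(\lambda,\lambda)=P$. Our arguments extend to
this situation.

\st{Theorem 4}{Let $R$ be a Yang-Baxter map, not necessarily primitive,
with $R(\lambda,\lambda)=P$. Then $\Gamma$ is dense in a linear algebraic
group $G$ with an open orbit on $X$. If $G$ is reductive, then up to
equivalence $X$ is a product of irreducible compact Hermitian symmetric
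spaces and {\rm (\ref{pole})}, {\rm (\ref{cybe})}, {\rm (\ref{sys})} hold.
In a suitable basis $A$ is block diagonal, and each block is a rational
function on a curve of genus $0$ or $1$.}

\pf Let $Z\subset(X\times\Delta)^2$ be the hypersurface of the moving poles
of $\rho$. By the proof of Lemma 1 and by (\ref{map}), it is invariant
under the diagonal action of generic $a_q$. Apply $a_q$ to a generic point
$(p,(z,\zeta))$ of $Z$ and let $\mu\to\zeta$. Since $a_q(\zeta)z\to y$, we
find that $Z$ contains the generic pair $(a_qp,q)$. So $Z$ is empty, and
the second half of the proof of Lemma 1 gives the group $G$.

The element $b=a_pa_{p'}^{-1}$ contracts a generic point to $x$ as
$\zeta\to\lambda$. Hence invariant functions are constant on $X$, and
central elements of $G$ fix generic $x$. So $G$ has an open orbit and
trivial centre, and in particular it is linear.

If $G$ is reductive, it is thus semisimple. Embed the orbit in the
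projective space of a representation which it spans. Write
$b=g_1t^hg_2$ with $g_1,g_2\in G({\bf C}[[t]])$. As $t\to0$ this tends to
the projection onto the lowest eigenspace of $h$, composed with $g_1(0)$
and $g_2(0)$. All generic points have the same limit $x$, so this
eigenspace is a line. The stabilizer of $x$ therefore contains a conjugate
of $Q$, and $\dim X\le\dim\g_{\ge1}$.

Each simple factor of $b$ contracts the corresponding factor of $X$, so it
has a pole at $\lambda$. The proof of (\ref{dim}) now applies, with the
claim about 1-jets checked on each simple ideal. It gives $X=G/Q$,
$\g_{\ge2}=0$ and (\ref{pole}). The proofs of (\ref{cybe}), (\ref{sys}) and
(\ref{key}) did not use the simplicity of $\g$.

For each simple ideal $\g^i$ the diagonal block of $r$ satisfies
(\ref{cybe}). So it defines $W_i$, $O_i$ and the fraction field $K_i$ of
$O_i$, of genus at most $1$. Suppose that $A(q)\g^i=\g^j$. Project
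(\ref{key}) to $\g^j$ and expand it in $\lambda$. We see that $A(q)$ maps a
subspace $W_i'\subset W_i$ of finite codimension into $W_j$. For
$\phi\in O_i$ there is a non-zero $w\in W_i'$ with $\phi w\in W_i'$, and
hence $\phi\in K_j$. So the fields $K_i$ coincide along each cycle of the
permutation $i\mapsto j$. Since $W_i'$ spans $K_iW_i$ over $K_i$, the block
of $A(q)$ corresponding to this cycle is defined over $K_i$. \epf

\end{document}
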